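\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\lt}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\vv}{\mathbf{v}}

\begin{document}
\title[Ruelle spectrum of almost every analytic expanding map]{Sharp lower bounds for the Ruelle spectrum of almost every analytic expanding map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ruelle eigenvalues of almost every analytic expanding circle map satisfy $e^{-Cn}\leq|\lambda_n|\leq e^{-cn}$ for all large $n$, and that the same holds on the $k$-torus with $n^{1/k}$ in place of $n$. The proof rests on a positivity identity for high derivatives of the dynamical determinant and on the Remez inequality.
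\end{abstract}

\maketitle

\section{Introduction and statement}

The correlations of an analytic expanding map have an asymptotic expansion governed by the eigenvalues of its transfer operator, which form the \emph{Ruelle spectrum}. Upper bounds for these eigenvalues go back to Ruelle \cite{Ruelle}. Lower bounds are more delicate, because the operator is far from normal and may have no non-zero eigenvalue other than $1$. Our aim is to show that, for almost every map, the classical upper bound gives the true order of decay of the whole sequence.

Let $\T=\R/2\pi\Z$ and $k\geq1$. We call a real-analytic map $\tau:\T^k\to\T^k$ \emph{expanding} if there is $\gamma>1$ such that $|D\tau(x)v|\geq\gamma|v|$ for all $x$ and $v$. The transfer operator
\[
(\lt_\tau f)(x)=\sum_{\tau(y)=x}\frac{f(y)}{|\det D\tau(y)|}
\]
is compact on suitable spaces of functions holomorphic near $\T^k$, and its eigenvalues do not depend on the space. We list them as $\lambda_1(\tau),\lambda_2(\tau),\dots$, with multiplicities and by non-increasing modulus, adding zeros if necessary. It is known \cite{Ruelle,Fried,BJ} that
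\begin{equation}\label{eq:upper}
|\lambda_n(\tau)|\leq c_1\exp(-c_2n^{1/k})
\end{equation}
for some $c_1,c_2>0$. In the other direction, Bandtlow and Naud \cite{BN} proved that a dense set of analytic expanding circle maps satisfies
\begin{equation}\label{eq:BN}
\limsup_{n\to\infty}|\lambda_n(\tau)|\exp(n^{1+\epsilon})>0\qquad\text{for all }\epsilon>0\,.
\end{equation}
This identifies the exponent in \eqref{eq:upper}, but it concerns only a subsequence and does not exclude super-exponential decay.

To state our results, let $S_\sigma=\{x\in\C^k:\max_i|\Im x_i|<\sigma\}$. Let $\B_\sigma$ be the real Banach space of $2\pi\Z^k$-periodic functions which are holomorphic on $S_\sigma$, continuous on its closure and real on $\R^k$, with the supremum norm $\|\cdot\|_\sigma$. We identify a map with a lift $\tau(x)=Ax+h(x)$, where $A$ is an integer matrix and $h$ is periodic, and we write $\E_\sigma$ for the set of expanding maps with $h\in\B_\sigma^k$. For each $A$ this is an open subset of $\B_\sigma^k$, and every analytic expanding map belongs to $\E_\sigma$ for small $\sigma$. When $k=1$, the substitution $z=e^{ix}$ turns $S_\sigma$ into an annulus and gives the setting of \cite{BN}.

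A Borel subset of a Banach space is \emph{shy} if some compactly supported probability measure vanishes on all its translates \cite{HSY}. Shy sets have empty interior, and in finite dimensions they are the Lebesgue null sets. As usual, \emph{almost every} means outside a shy set. Finally, for a circle map $\tau$ with invariant density $\rho$, normalised to have mean one, we put
\[
\Lambda(\tau)=\max_{x\in\T}\rho(\tau(x))\,|\tau'(x)|\,.
\]

\begin{thm}\label{thm:circle}
For analytic expanding maps of the circle the following statements hold.
\begin{enumerate}
\item Let $\sigma>0$. Almost every $\tau\in\E_\sigma$ satisfies
\begin{equation}\label{eq:main}
\liminf_{n\to\infty}\frac1n\log|\lambda_n(\tau)|\geq-4\sigma\Lambda(\tau)\,.
\end{equation}
In particular, there is $C>0$ with $|\lambda_n(\tau)|\geq e^{-Cn}$ for all $n\geq1$.
\item With $\limsup$ in place of $\liminf$, inequality \eqref{eq:main} holds on a dense $G_\delta$ subset of $\E_\sigma$.
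\item For every $\tau_0$ there are $c,C>0$ such that, for all small $\sigma>0$, almost every $\tau$ in some neighbourhood of $\tau_0$ in $\E_\sigma$ satisfies
\[
e^{-C\sigma n}\leq|\lambda_n(\tau)|\leq e^{-c\sigma n}\qquad\text{for all large }n\,.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:torus}
Let $k\geq1$ and $\sigma>0$. For almost every expanding map $\tau\in\E_\sigma$ of $\T^k$ there is $C>0$ such that
\[
|\lambda_n(\tau)|\geq\exp(-Cn^{1/k})\qquad\text{for all }n\geq1\,.
\]
\end{thm}

Compared with \eqref{eq:BN}, the loss of $\epsilon$ disappears, the bound holds for every $n$, and the set of good maps is of full measure as well as dense. The third part of Theorem~\ref{thm:circle} shows that the linear dependence on $\sigma$ in \eqref{eq:main} is the right one as $\sigma\to0$. In terms of $N_\tau(r)=\#\{n:|\lambda_n(\tau)|\geq r\}$, we obtain for almost every map
\[
C^{-1}|\log r|^k\leq N_\tau(r)\leq C|\log r|^k\qquad(0<r<1/2)\,.
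\]
Some exceptions are unavoidable, since $1$ is the only non-zero eigenvalue of the circle map $x\mapsto dx$.

The measure behind these statements is explicit. For $m\in\Z^k$ write $|m|=\sum_i|m_i|$ and $\varphi_m(x)=\cos(m\cdot x)+\sin(m\cdot x)$. Fix $\eta>0$, let the $\xi_m$ be independent and uniformly distributed in $[-1,1]$, and set
\begin{equation}\label{eq:random}
g_\xi=\sum_{m\in\Z^k}\xi_mb_m\varphi_m\in\B_\sigma\,,\qquad b_m=\eta\,(1+|m|)^{-k-1}e^{-\sigma|m|}\,.
\end{equation}
With $\vv=(1,0,\dots,0)$, we prove that for \emph{every} analytic map $\tau_0$, the map $\tau_0+g_\xi\vv$ almost surely satisfies \eqref{eq:main} (if $k=1$) and the bound of Theorem~\ref{thm:torus}, provided it is expanding.

The proof of \eqref{eq:BN} starts from the explicit spectra of Blaschke products \cite{SBJ,BJS} and propagates their growth by plurisubharmonicity, following Christiansen's work in scattering theory \cite{Christiansen}. The same strategy gives optimal exponents on dense sets for a class of holomorphic transfer operators \cite{Naud} and for Anosov diffeomorphisms of $\T^2$ \cite{Jez1}. Generic properties of finitely many eigenvalues at a time are studied in \cite{Jez2}. We need no explicit example. Instead we show that, at every map, the $n$-th coefficient of the dynamical determinant has a large derivative of order $n$. Two ingredients have precedents elsewhere. Bounding a positive sum over periodic orbits by one of its terms is a familiar way of producing resonances, see for instance \cite{JZ}. The use of random perturbations to keep a determinant from being too small is central to the work of Hager and Sj\"ostrand \cite{HS}.

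The argument proceeds as follows. Section~\ref{sec:det} introduces the coefficients of the determinant and their derivatives with respect to the map. In Section~\ref{sec:pos} we find test functions on which these derivatives become sums of terms of one sign. Section~\ref{sec:tools} collects some inequalities for polynomials. In Section~\ref{sec:orbits} we construct periodic orbits which make one of the terms large. The last section passes from large derivatives to large values and completes the proofs.

We do not prove a Weyl law: whether $|\lambda_n(\tau)|^{1/n}$ converges for almost every circle map remains open, and the constant $4\Lambda(\tau)$ is not expected to be optimal. Nor do we decide whether the exceptional set contains a map with infinitely many non-zero eigenvalues decaying super-exponentially.

\section{The dynamical determinant and its dependence on the map}\label{sec:det}

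In this section we reduce the problem to a lower bound for the Taylor coefficients of the dynamical determinant, and we show that these coefficients depend holomorphically on the map. Until Section~\ref{sec:proof} we fix an analytic expanding map $\tau$. Positive constants $c,C$ may depend on $\tau$ and may change from line to line.

We first recall some standard facts \cite{Ruelle,Fried,Baladi}. The eigenvalue $\lambda_1=1$ is simple and all others lie in the open unit disk. Its eigenfunction $\rho$ is analytic and positive, and the corresponding invariant probability measure $\mu$ is mixing. On bounded holomorphic functions in a thin neighbourhood of $\T^k$, the compact operator $\lt_\tau$ depends continuously in norm on $\tau\in\E_\sigma$. Hence so do $|\lambda_n(\tau)|$ and $\Lambda(\tau)$. Two orbits which stay within a sufficiently small distance $2r_0\leq 1$ of each other coincide, so distinct fixed points of $\tau^m$ are at least $C^{-m}$ apart. The traces are given by
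\[
t_m=\sum_{n\geq1}\lambda_n^m=\sum_{\tau^m(p)=p}\frac1{|\det(I-D\tau^m(p))|}\,,
\]
and we define real numbers $a_n=a_n(\tau)$ by
\begin{equation}\label{eq:det}
\prod_{n\geq1}(1-\lambda_nz)=\exp\Big(-\sum_{m\geq1}\frac{t_m}{m}z^m\Big)=\sum_{n\geq0}(-1)^na_nz^n\,.
\end{equation}

\begin{lem}\label{lem:coef}
For every $\theta\in(0,1)$ there is $C$ such that $|a_n|\leq C|\lambda_j|^{\theta(n-j)}$ for all $n>j\geq1$.
\end{lem}

\begin{proof}
The number $a_n$ is the sum of all products of $n$ eigenvalues with distinct indices, and each such product has modulus at most $|\lambda_j|^{n-j}$. Therefore
\[
|a_n|\leq|\lambda_j|^{\theta(n-j)}\prod_{i\geq1}\big(1+|\lambda_i|^{1-\theta}\big)\,,
\]
and the product converges by \eqref{eq:upper}.
\end{proof}

\begin{propo}\label{prop:holo}
For every small $s>0$ there are $r,C>0$ such that, for all $n$, the function $g\mapsto a_n(\tau+g\vv)$ extends holomorphically to the ball $\|g\|_s<r$ in the complexification of $\B_s$ and is bounded there by $C^n$.
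\end{propo}

\begin{proof}
Fix $1<\gamma_2<\gamma_1<\gamma$. Choose $\delta<\min(r_0,s/4)$ so small that, for all $p\in\T^k$, we have $\|(D\tau)^{-1}\|\leq\gamma_1^{-1}$ on the complex ball $B(p,\delta)$, and the inverse branch $\phi_p$ sending $\tau(p)$ to $p$ is holomorphic and $\gamma_1^{-1}$-Lipschitz on $B(\tau(p),2\delta)$. Given a periodic orbit $(p_j)_{j\in\Z/m\Z}$, consider the map
\[
(x_j)_j\mapsto\big(\phi_{p_j}(x_{j+1}-g(x_j)\vv)\big)_j\,.
\]
If $r$ is small, independently of the orbit, this is a contraction of the product of the closed balls of radius $\delta$ about the $p_j$. Its fixed point is a periodic orbit of $\tau+g\vv$ which depends holomorphically on $g$. Distinct fixed points of $\tau^m$ have distinct continuations, since $\delta<r_0$. For real $g$ we obtain all fixed points of $(\tau+g\vv)^m$ in this way. Indeed, $(\tau+g\vv)^m-\mathrm{id}$ is a covering of $\T^k$, so their number is $|\det(A^m-I)|$ for all such $g$.

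After reducing $r$, the derivative $M$ of $(\tau+g\vv)^m$ at any of these points satisfies $\|M^{-1}\|\leq\gamma_2^{-m}$, whence $|\det(I-M)|\geq(\gamma_2-1)^k$. In particular, the sign of $\det(I-M)$ does not change as $g$ varies over real functions. Thus $t_m$ extends holomorphically with $|t_m|\leq C^m$, and the claim follows from \eqref{eq:det}.
\end{proof}

Our main object is the $n$-th differential of the $n$-th coefficient,
\[
B_n(g_1,\dots,g_n)=\partial_{w_1}\cdots\partial_{w_n}\,a_n\Big(\tau+\sum_jw_jg_j\vv\Big)\Big|_{w=0}\,.
\]
It is a symmetric $n$-linear form on complex-valued analytic functions. By Cauchy's inequality, for every small $s$ there is $C$ with
\begin{equation}\label{eq:cauchy}
|B_n(g_1,\dots,g_n)|\leq(Cn)^n\prod_j\|g_j\|_s\,.
\end{equation}
Writing $e_m(x)=e^{im\cdot x}$, we measure its size on low frequencies by
\[
M_n(R)=\max\big\{|B_n(e_{m_1},\dots,e_{m_n})|:m_j\in\Z^k,\ |m_1|+\dots+|m_n|\leq R\big\}\,.
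\]

\begin{lem}\label{lem:trunc}
For every small $s>0$ and every $\theta\in(0,1)$ there is $C$ with the following property. If $R\geq1$ and $g_1,\dots,g_n$ are bounded by $1$ on $\T^k$, then
\[
|B_n(g_1,\dots,g_n)|\leq(3R)^{kn}M_n(R)+(Cn)^ne^{-\theta sR}\prod_j\|g_j\|_s\,.
\]
\end{lem}

\begin{proof}
Expand each $g_j$ in a Fourier series. The coefficient of $e_m$ is bounded both by $1$ and by $e^{-s|m|}\|g_j\|_s$. At most $(3R)^{kn}$ terms have $\sum_j|m_j|\leq R$, and these give the first contribution. To the others we apply \eqref{eq:cauchy} with $s'=(1-\theta)s/2$ in place of $s$. Since $\|e_m\|_{s'}=e^{s'|m|}$ and $s-s'=\theta s+s'$, their sum is at most
\[
(Cn)^ne^{-\theta sR}\Big(\sum_{m\in\Z^k}e^{-s'|m|}\Big)^n\prod_j\|g_j\|_s\,.\qedhere
\]
\end{proof}

\section{A positivity identity}\label{sec:pos}

The expansion of $a_n$ over periodic orbits is an alternating sum with enormous cancellation. We now show that the signs can be removed from the corresponding expansion of $B_n$.

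For a permutation $\pi$ of $\{1,\dots,n\}$ define $\Psi_\pi:(\T^k)^n\to(\T^k)^n$ by
\[
\Psi_\pi(x)=\big(\tau(x_j)-x_{\pi(j)}\big)_{1\leq j\leq n}\,,
\]
and put $Z_\pi=\Psi_\pi^{-1}(0)$ and $J_\pi=|\det D\Psi_\pi|$. A point of $Z_\pi$ amounts to a fixed point $q$ of $\tau^m$ for each cycle of $\pi$, where $m$ is the length of the cycle. At such a point $J_\pi$ is the product of the numbers $|\det(I-D\tau^m(q))|$. In particular $0<J_\pi\leq C^n$ on $Z_\pi$, and expanding the exponential in \eqref{eq:det} gives
\begin{equation}\label{eq:an}
a_n=\frac1{n!}\sum_\pi\sgn\pi\sum_{p\in Z_\pi}\frac1{J_\pi(p)}\,.
\end{equation}

Let $\mathcal A_n$ be the algebra of finite sums of products $g_1(x_1)\cdots g_n(x_n)$ of analytic functions on $\T^k$. We regard $B_n$ as a linear form on $\mathcal A_n$. Given a column vector $f$ of $2n$ analytic functions on $\T^k$, consider the determinants
\begin{align*}
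V(x)&=\det\big(f(x_1),\dots,f(x_n),f(\tau(x_1)),\dots,f(\tau(x_n))\big)\,,\\
U(x)&=\det\big(f(x_1),\dots,f(x_n),\partial_1f(x_1),\dots,\partial_1f(x_n)\big)\,,
\end{align*}
where $\partial_1$ is the derivative in the direction $\vv$. Both belong to $\mathcal A_n$. Both are symmetric, because exchanging two variables exchanges two pairs of columns.

\begin{propo}\label{prop:identity}
For every symmetric $Q\in\mathcal A_n$ we have
\[
B_n(VQ)=(-1)^n\sum_\pi\sum_{p\in Z_\pi}\frac{U(p)Q(p)}{J_\pi(p)}\,.
\]
\end{propo}

\begin{proof}
We first differentiate \eqref{eq:an}, by a form of Lagrange inversion. Let $g$ be real. Replacing $\tau$ by $\tau+tg\vv$ replaces $\Psi_\pi$ by $\Psi_\pi+tG$, where $G(x)=(g(x_j)\vv)_j$. Near $p\in Z_\pi$ we use the coordinates $y=\Psi_\pi(x)$, with components $y_{j,i}$ for $j\leq n$ and $i\leq k$. Let $\chi_\epsilon$ be a smooth approximate identity and consider, near $y=0$,
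\[
I_\epsilon(t)=\int\chi_\epsilon(y+tG)\,J_\pi^{-1}\,dy\,.
\]
Taking $y+tG$ as a new variable shows that, for small $t$, the function $I_\epsilon$ converges with all its derivatives to $1/|\det D(\Psi_\pi+tG)|$ evaluated at the zero of $\Psi_\pi+tG$ near $p$. We differentiate $I_\epsilon$ $n$ times at $t=0$, integrate by parts and let $\epsilon\to0$. This yields
\begin{equation}\label{eq:lagrange}
B_n(W)=(-1)^n\sum_\pi\sgn\pi\sum_{p\in Z_\pi}\ \sum_{|\alpha|=n}\frac1{\alpha!}\,\partial^\alpha\Big(\frac{W(x^\alpha)}{J_\pi(x)}\Big)\Big|_{y=0}
\end{equation}
for $W(x)=g(x_1)\cdots g(x_n)$. Here $\alpha=(\alpha_1,\dots,\alpha_n)$ is a multi-index, $\partial^\alpha=\prod_j(\partial/\partial y_{j,1})^{\alpha_j}$, and $x^\alpha$ is the $n$-tuple in which $x_j$ is repeated $\alpha_j$ times. Functions of this form span the symmetric elements of $\mathcal A_n$, so \eqref{eq:lagrange} holds for $W=VQ$.

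Since $V$ vanishes whenever two of its arguments are equal, only $\alpha=(1,\dots,1)$ contributes. In $V$, subtract the column $f(x_{\pi(j)})$ from the column $f(\tau(x_j))=f(x_{\pi(j)}+y_j)$. The latter becomes
\[
\sum_{i=1}^ky_{j,i}\,\partial_if(p_{\pi(j)})+O(|y|^2)\,.
\]
Hence $V$ vanishes to order at least $n$ at $y=0$, and the coefficient of $y_{1,1}\cdots y_{n,1}$ in its Taylor series is
\[
\det\big(f(p_1),\dots,f(p_n),\partial_1f(p_{\pi(1)}),\dots,\partial_1f(p_{\pi(n)})\big)=\sgn\pi\cdot U(p)\,.
\]
All $n$ derivatives in \eqref{eq:lagrange} must therefore fall on $V$, and the two factors $\sgn\pi$ cancel.
\end{proof}

\begin{cor}\label{cor:pos}
Let $Q\in\mathcal A_n$ be symmetric, and suppose that $UQ$ is a constant multiple of a non-negative function. If $p=(p_1,\dots,p_n)$ lists the points of a union of periodic orbits, then
\[
|B_n(VQ)|\geq C^{-n}|U(p)Q(p)|\,.
\]
\end{cor}

\begin{proof}
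The point $p$ belongs to some $Z_\pi$, and there is no cancellation in Proposition~\ref{prop:identity}.
\end{proof}

\section{Polynomial tools}\label{sec:tools}

Here we quote three inequalities for real polynomials and derive a consequence for trigonometric polynomials. The first is the Remez inequality in several variables, due to Brudnyi and Ganzburg \cite{BG}. The second is Markov's inequality, applied in one variable at a time. The third is due to Wongkew \cite{Wongkew}.

\begin{propo}\label{prop:tools}
Let $P$ be a non-zero real polynomial on $\R^N$ of degree at most $q$, and let $\Gamma$ be a cube of side $\delta$ with edges parallel to the axes.
\begin{enumerate}
\item If $E\subset\Gamma$ has relative volume at least $\kappa>0$, then $\sup_\Gamma|P|\leq(4N/\kappa)^q\sup_E|P|$.
\item For every $i$ we have $\sup_\Gamma|\partial_iP|\leq(2q^2/\delta)\sup_\Gamma|P|$.
\item Inside a given ball, the $\epsilon$-neighbourhood of $\{P=0\}$ has volume at most $C\sum_{j=1}^N(q\epsilon)^j$, where $C$ depends only on $N$ and on the radius of the ball.
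\end{enumerate}
\end{propo}

By the degree of a trigonometric polynomial on $\T^k$ we mean its largest degree in a single variable.

\begin{lem}\label{lem:sublevel}
Let $f$ be a real trigonometric polynomial of degree at most $D\geq1$ with $\max_{\T^k}|f|=1$. For $t>0$ put $E_t=\{x\in\T^k:|f(x)|\leq e^{-tD}\}$. If $0<\epsilon\leq1/D$, the $\epsilon$-neighbourhood of $E_t$ has volume at most $C(e^{-t/(2k)}+D\epsilon)$, where $C$ depends only on $k$.
\end{lem}

\begin{proof}
We may assume $|f(0)|=1$. Cover $\T^k$ by the $2^k$ cubes of side $\pi$ with a vertex at $0$. On such a cube, with centre $x^0$, take coordinates $y_i=\tan((x_i-x^0_i)/2)\in[-1,1]$. They are bi-Lipschitz on the $1$-neighbourhood of the cube. With $w=\prod_i(1+y_i^2)^D$, the function $P=fw$ is a polynomial in $y$ of degree at most $2kD$, and $1\leq w\leq2^{kD}$ on the cube. Thus $\sup|P|\geq1$, while $|P|\leq2^{kD}e^{-tD}$ on $E_t$. By Proposition~\ref{prop:tools}(1), the set $E_t$ has volume at most $Ce^{-t/(2k)}$.

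Any other point of its $\epsilon$-neighbourhood lies within $\epsilon$ of $\{|f|=e^{-tD}\}$. In each chart this level set is the zero set of the non-zero polynomial $P^2-e^{-2tD}w^2$, whose degree is at most $4kD$. Proposition~\ref{prop:tools}(3) finishes the proof.
\end{proof}

\section{Well-spread periodic orbits}\label{sec:orbits}

In this section we construct periodic orbits for which Corollary~\ref{cor:pos} gives a good bound, and we deduce our key estimate for $M_n$. On the circle a single long orbit will do. For $k=1$ set
\[
H(x)=\int_0^x\rho(t)\,dt\,,\qquad u(x)=e^{iH(x)}\,.
\]
Then $u$ is an analytic diffeomorphism from $\T$ to the unit circle, and it sends $\mu$ to normalised arc length.

\begin{lem}\label{lem:circleorbit}
Let $k=1$. For all large $n$ there is a periodic orbit $p_0,\dots,p_{n-1}$ of least period $n$ such that
\[
\sum_{i<j}\log|u(p_i)-u(p_j)|\geq-o(n^2)\,.
\]
\end{lem}

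\begin{proof}
Put $\Delta_j(x)=|u(x)-u(\tau^j(x))|$. We claim that
\begin{equation}\label{eq:return}
\mu\{\Delta_j\leq\delta\}\leq C\delta\qquad(j\geq1,\ \delta>0)\,.
\end{equation}
Divide $\T$ into intervals $I$, each mapped by $\tau^j$ once around the circle. By bounded distortion, $|(\tau^j)'-1|\geq(1-\gamma^{-1})|(\tau^j)'|\geq c/|I|$ on $I$. So $\tau^j-\mathrm{id}$ is monotone on $I$, and its image has length at most $4\pi$. The subset of $I$ on which it is within $\delta$ of $2\pi\Z$ therefore has length at most $C\delta|I|$. Summing over $I$ proves \eqref{eq:return}.

By \eqref{eq:return}, the integrals of $\log\Delta_j$ and $\log\max(\Delta_j,\delta)$ against $\mu$ differ by at most $C\delta$. By mixing, as $j\to\infty$ the second integral tends to
\[
\iint\log\max(|u(x)-u(y)|,\delta)\,d\mu(x)\,d\mu(y)\geq\iint\log|u(x)-u(y)|\,d\mu(x)\,d\mu(y)=0\,.
\]
Hence the integrals $\int\log\Delta_j\,d\mu$ are finite and have a non-negative lower limit. Let $\ell=\lceil n^{1/3}\rceil$ and $n'=n-\ell$, and set
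\[
\Phi(x)=\sum_{0\leq i<j<n'}\log|u(\tau^i(x))-u(\tau^j(x))|\,.
\]
Invariance of $\mu$ gives $\int\Phi\,d\mu\geq-o(n^2)$. On the other hand $\Phi\leq n\log n$, by Hadamard's inequality for the Vandermonde determinant. It follows that $\Phi\geq-o(n^2)$ on a set of measure at least $1/2$. Moreover, by \eqref{eq:return}, the points $u(\tau^i(x))$ with $i<n'$ are $n^{-3}$-separated outside a set of measure $C/n$. Fix a point $x$ with both properties.

We now close its orbit. Working with lifts, choose $b\in2\pi\Z$ with $|\tau^n(x)-b-x|\leq\pi$, and let $p$ be the fixed point of the contraction $y\mapsto\tau^{-n}(y+b)$ of $\R$. Then
\[
|\tau^n(p)-\tau^n(x)|\leq|p-x|+\pi\leq\gamma^{-n}|\tau^n(p)-\tau^n(x)|+\pi\,,
\]
so the points $p_i=\tau^i(p)$ satisfy $|p_i-\tau^i(x)|\leq C\gamma^{-\ell}$ for $i<n'$. Consequently the $u(p_i)$ with $i<n'$ are $\frac12n^{-3}$-separated, and the pairs among them contribute $\Phi(x)+o(1)$ to the sum in the statement. Since $n'>n/2$, the least period of $p$ is $n$.

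Each of the last $\ell$ points $u(p_j)$ lies at distance less than $\frac14n^{-3}$ from at most one of the first $n'$, and any two points of the orbit are at least $C^{-n}$ apart. The remaining pairs therefore contribute at least $-C(\ell n\log n+\ell^2n)$, which is $o(n^2)$.
\end{proof}

In higher dimensions we use many short orbits and choose them one after another.

\begin{lem}\label{lem:short}
There is $K>0$ such that the following holds for all large $D$, with $\ell=\lfloor\sqrt D\rfloor$. For every real trigonometric polynomial $f$ of degree at most $D$ with $\max_{\T^k}|f|=1$, there is an orbit $\Oo$ of period dividing $\ell$ such that
\[
\sum_{p\in\Oo}\log|f(p)|\geq-KD\cdot\#\Oo\,.
\]
\end{lem}

\begin{proof}
Let $\mu_\ell$ be the measure which gives mass $|\det(I-D\tau^\ell(p))|^{-1}$ to each fixed point $p$ of $\tau^\ell$. It is invariant, and its total mass $t_\ell$ tends to $1$. Let $\Omega_p$ be the image of the real ball $B(p,r_0)$ under the inverse branch of $\tau^\ell$ fixing $p$. Then $\Omega_p\subset B(p,\gamma^{-\ell})$, and bounded distortion gives
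\[
\mu_\ell(\{p\})\leq C|\det D\tau^\ell(p)|^{-1}\leq C\operatorname{vol}(\Omega_p)\,.
\]
The sets $\Omega_p$ are disjoint, for if $\Omega_p$ meets $\Omega_q$ then the orbits of $p$ and $q$ stay within $2r_0$ of each other. Thus $\mu_\ell(E_t)$ is at most a constant times the volume of the $\gamma^{-\ell}$-neighbourhood of $E_t$. Put $t_0=(\log D)^2$. For large $D$, Lemma~\ref{lem:sublevel} gives
\[
\mu_\ell(E_t)\leq C\big(e^{-t/(2k)}+D\gamma^{-\ell}\big)\leq2Ce^{-t/(2k)}\qquad(0<t\leq t_0)\,.
\]
Let $X$ be the set of fixed points of $\tau^\ell$ whose orbit avoids $E_{t_0}$. By invariance, $\mu_\ell(X)\geq t_\ell-\ell\mu_\ell(E_{t_0})\geq1/2$ for large $D$. Also
\[
-\frac1D\int_X\log|f|\,d\mu_\ell\leq\int_0^{t_0}\mu_\ell(E_t)\,dt\leq4kC\,.
\]
Since $\mu_\ell$ is constant on each orbit, some orbit in $X$ has the required property with $K=8kC$.
\end{proof}

\begin{lem}\label{lem:torusorbit}
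Let $N$ be large and $D=\lceil N^{1/k}\rceil$. There are a union of periodic orbits $\{p_1,\dots,p_n\}$ with $N\leq n\leq2N$, and a vector of $2n$ real trigonometric polynomials of degree at most $3D$, each bounded by $1$ on $\T^k$, whose determinant $U$ satisfies
\[
|U(p_1,\dots,p_n)|\geq e^{-CDn}\,.
\]
\end{lem}

\begin{proof}
Start with $\Pp=\emptyset$. As long as $\#\Pp<N<(2D+1)^k$, there is a real trigonometric polynomial $f$ of degree at most $D$ which vanishes on $\Pp$ and has $\max|f|=1$. Let $\Oo$ be the orbit provided by Lemma~\ref{lem:short}. It is disjoint from $\Pp$, because $f$ has no zero on it. With $\psi(x)=\frac1k\sum_i\sin^2(x_i/2)$, we attach to each $p\in\Oo$ the two functions
\[
f_p(x)=f(x)^2\prod_{q\in\Oo\setminus\{p\}}\psi(x-q)\,,\qquad\tilde f_p(x)=f_p(x)\sin((x-p)\cdot\vv)\,.
\]
They are bounded by $1$ and have degree at most $2D+\ell\leq3D$. They vanish together with their first derivatives on $\Pp$ and on $\Oo\setminus\{p\}$. The points of $\Oo$ are $C^{-\ell}$-separated and $\ell^2\leq D$, so $f_p(p)\geq e^{-CD}f(p)^2$. Hence $\prod_{p\in\Oo}f_p(p)\geq e^{-CD\#\Oo}$.

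Add $\Oo$ to $\Pp$ and repeat until $n=\#\Pp\geq N$. Then $n\leq N+\ell\leq2N$. After reordering its columns, the matrix defining $U$ is block triangular. Its diagonal blocks have size $2\times2$ and determinants $f_p(p)^2$, and the lemma follows.
\end{proof}

We can now prove the key estimate. It holds for every analytic expanding map, including the linear ones.

\begin{propo}\label{prop:key}
Let $\tau$ be an analytic expanding map of $\T^k$.
\begin{enumerate}
\item If $k=1$ and $L>\Lambda(\tau)$, then $M_n(Ln^2)\geq e^{-o(n^2)}$ as $n\to\infty$.
\item For any $k$ there is $L>0$ such that, for all large $N$, some $n\in[N,2N]$ satisfies
\[
M_n(Ln^{1+1/k})\geq\exp(-Ln^{1+1/k})\,.
\]
\end{enumerate}
\end{propo}

\begin{proof}
For (1), take $f=(u^a)_{-n\leq a<n}$ and $Q(x)=\prod_ju(x_j)$. Write $u_j=u(x_j)$ and note that $u'=i\rho u$. The confluent Vandermonde formula gives
\[
U(x)=\pm\prod_j\big(i\rho(x_j)u_j^{1-2n}\big)\prod_{j<l}(u_j-u_l)^4\,.
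\]
On the unit circle $(u_j-u_l)^4=|u_j-u_l|^4u_j^2u_l^2$, so
\[
U(x)Q(x)=\pm i^n\prod_j\rho(x_j)\prod_{j<l}|u_j-u_l|^4\,,
\]
with a sign depending only on $n$. Corollary~\ref{cor:pos} and Lemma~\ref{lem:circleorbit} now yield $|B_n(VQ)|\geq e^{-o(n^2)}$.

The function $VQ$ is a sum of $(2n)!$ terms $\pm\prod_jg_j(x_j)$ with
\[
g_j=\exp\big(i(\alpha_j+1)H+i\beta_jH\circ\tau\big)\,.
\]
Here the $\alpha_j$ and $\beta_j$ together enumerate $\{-n,\dots,n-1\}$, so that $\sum_j(|\alpha_j|+|\beta_j|)=n^2$. One of these terms satisfies $|B_n(g_1,\dots,g_n)|\geq e^{-o(n^2)}$.

Let $\Lambda_s$ be the supremum of $\max(|H'|,|(H\circ\tau)'|)$ over $S_s$. The equation $\lt_\tau\rho=\rho$ implies $\rho\leq(\rho\circ\tau)|\tau'|$ on $\T$, so $\Lambda_s\to\Lambda(\tau)$ as $s\to0$. We have $|g_j|=1$ on $\T$ and
\[
\prod_j\|g_j\|_s\leq\exp\big(s\Lambda_s(n^2+n)\big)\,.
\]
Choose $s>0$ small and $\theta<1$ so that $\Lambda_s<\theta L$, and apply Lemma~\ref{lem:trunc} with $R=Ln^2$. Its second term is at most $e^{-cn^2}$ for large $n$, and $(3R)^n=e^{o(n^2)}$. This proves (1).

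For (2), take the vector $f=(f_1,\dots,f_{2n})$ from Lemma~\ref{lem:torusorbit} and put $Q=U$. As $U$ is real, Corollary~\ref{cor:pos} gives $|B_n(VU)|\geq e^{-CDn}$. The function $VU$ is a sum of $((2n)!)^2$ terms $\pm(3D)^n\prod_jg_j(x_j)$, where each $g_j$ has the form
\[
(3D)^{-1}\,f_a\cdot(f_b\circ\tau)\cdot f_{a'}\cdot\partial_1f_{b'}\,.
\]
By Bernstein's inequalities, $|g_j|\leq1$ on $\T^k$ and $\|g_j\|_s\leq e^{CD}$ for a fixed small $s$. Since $D\leq2n^{1/k}$, one of the terms satisfies
\[
|B_n(g_1,\dots,g_n)|\geq\exp(-Cn^{1+1/k})\,,\qquad\prod_j\|g_j\|_s\leq\exp(Cn^{1+1/k})\,.
\]
It remains to apply Lemma~\ref{lem:trunc} with $\theta=1/2$ and $R=Ln^{1+1/k}$, where $L$ is sufficiently large.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

Fix an analytic map $\tau_0$ of $\T^k$, not necessarily expanding, and put $\tau_\xi=\tau_0+g_\xi\vv$ with $g_\xi$ as in \eqref{eq:random}. We first show that a large derivative almost surely forces a large value. The point is that the derivative has order $n$ only, so it can be detected on a very small cube at negligible cost.

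\begin{propo}\label{prop:as}
Almost surely, the following holds if $\tau_\xi$ is expanding. Let $K,L,\epsilon>0$. For every sufficiently large $n$ such that the map $\tau_\xi$ satisfies $M_n(Ln^{1+1/k})\geq\exp(-Kn^{1+1/k})$, we have
\[
|a_n(\tau_\xi)|\geq\exp\big(-(K+\sigma L+\epsilon)n^{1+1/k}\big)\,.
\]
\end{propo}

\begin{proof}
For given $n$, call the coordinates $\xi_m$ with $|m|\leq n^3$ \emph{active}. Their number $N$ is at most $(3n^3)^k$. Partition $[-1,1]^N$ into congruent cubes of side $\delta$, where
\[
\tfrac12\exp(-n^{1/(2k)})\leq\delta\leq\exp(-n^{1/(2k)})\,.
\]
The \emph{cell} $\Gamma(\xi)$ consists of those $\xi'$ whose active coordinates lie in the same cube as those of $\xi$ and whose other coordinates agree with those of $\xi$. Put $X_n(\xi)=|a_n(\tau_\xi)|$ if $\tau_\xi$ is expanding, and $X_n(\xi)=0$ otherwise. Call $\xi$ \emph{$n$-exceptional} if the set
\[
E(\xi)=\{\xi'\in\Gamma(\xi):X_n(\xi')\leq X_n(\xi)\}
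\]
has relative volume less than $n^{-2}$ in $\Gamma(\xi)$. For any real random variable $X$ with distribution function $F$, the event $F(X)<n^{-2}$ has probability at most $n^{-2}$. Applying this in each cell, we see that $\xi$ is $n$-exceptional with probability at most $n^{-2}$. By the Borel--Cantelli lemma, almost every $\xi$ is $n$-exceptional for only finitely many $n$.

Fix such a $\xi$ with $\tau_\xi$ expanding. The rest of the argument is deterministic, and the constants may depend on $\xi$. Let $n$ be large and as in the statement. Since $e_m=\frac{1+i}2\varphi_m+\frac{1-i}2\varphi_{-m}$, there are $m_1,\dots,m_n$ with $\sum_j|m_j|\leq Ln^{1+1/k}\leq n^3$ and
\[
|B_n(\varphi_{m_1},\dots,\varphi_{m_n})|\geq2^{-n}\exp(-Kn^{1+1/k})\,.
\]
Multiplying by $\prod_jb_{m_j}$, we find that $a_n$, as a function of the active coordinates, satisfies
\begin{equation}\label{eq:large}
\Big|\frac{\partial^na_n}{\partial\xi_{m_1}\cdots\partial\xi_{m_n}}(\xi)\Big|\geq\exp\big(-(K+\sigma L)n^{1+1/k}-O(n\log n)\big)\,.
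\end{equation}

The series $\sum_mb_m\|\varphi_m\|_\sigma$ converges. So, by Proposition~\ref{prop:holo}, this function is holomorphic and bounded by $C^n$ on a polydisk about $\xi$ whose radius $r$ does not depend on $n$. For large $n$, all maps in the cell $\Gamma(\xi)$ are expanding. Let $P$ be the Taylor polynomial of $a_n$ at $\xi$ of degree $q=\lceil n^{1+3/(4k)}\rceil$. Cauchy's inequality on complex lines through $\xi$ gives
\[
\sup_{\Gamma(\xi)}|a_n-P|\leq2C^n(\delta/r)^{q+1}\leq\omega_n:=\exp\big(-\tfrac12n^{1+5/(4k)}\big)\,.
\]
Thus $|P|\leq|a_n(\tau_\xi)|+\omega_n$ on $E(\xi)$, which has relative volume at least $n^{-2}$. Since $q\geq n$, the derivative in \eqref{eq:large} is also that of $P$. By parts (1) and (2) of Proposition~\ref{prop:tools}, its modulus is at most
\[
\Big(\frac{2q^2}\delta\Big)^n(4Nn^2)^q\big(|a_n(\tau_\xi)|+\omega_n\big)\,.
\]
The logarithm of the product of the first two factors is $O(n^{1+3/(4k)}\log n)=o(n^{1+1/k})$. Furthermore, $\omega_n$ is eventually smaller than $\exp(-Cn^{1+1/k})$ for any $C$. Comparison with \eqref{eq:large} completes the proof.
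\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
By Propositions~\ref{prop:key}(2) and~\ref{prop:as}, almost surely the following holds if $\tau_\xi$ is expanding. For every large $j$ there is $n\in[2j,4j]$ with $|a_n(\tau_\xi)|\geq\exp(-Cj^{1+1/k})$. Lemma~\ref{lem:coef} with $\theta=1/2$ gives $|a_n|\leq C|\lambda_j|^{j/2}$. Hence $|\lambda_j(\tau_\xi)|\geq\exp(-Cj^{1/k})$ for all large $j$. As $|\lambda_j|$ is non-increasing, the bound holds for all $j$ after increasing $C$.

The set of maps in $\E_\sigma$ which violate the conclusion is Borel, because each $|\lambda_j|$ is continuous. The law of $g_\xi\vv$ has compact support in $\B_\sigma^k$, since $\xi\mapsto g_\xi$ is continuous on $[-1,1]^{\Z^k}$. As $\tau_0$ was arbitrary, this law vanishes on every translate of that set, which is therefore shy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
By Proposition~\ref{prop:key}(1), we may apply Proposition~\ref{prop:as} with any $L>\Lambda(\tau_\xi)$ and any $K>0$. So, almost surely, if $\tau_\xi$ is expanding then
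\[
\liminf_{n\to\infty}\frac1{n^2}\log|a_n(\tau_\xi)|\geq-\sigma\Lambda(\tau_\xi)\,.
\]
Lemma~\ref{lem:coef} with $n=2j$ gives $\liminf_jj^{-1}\log|\lambda_j(\tau_\xi)|\geq-4\sigma\Lambda(\tau_\xi)/\theta$ for every $\theta<1$. Letting $\theta\to1$ we obtain \eqref{eq:main}. The exceptional set is shy for the same reason as above, which proves (1).

For each $N\geq1$, the set
\[
\bigcup_{n\geq N}\Big\{\tau\in\E_\sigma:|\lambda_n(\tau)|>\exp\big(-(4\sigma\Lambda(\tau)+1/N)\,n\big)\Big\}
\]
is open, and it is dense by (1). Intersecting over $N$ proves (2).

For (3), let $\tau_0$ be expanding and fix $1<\gamma<\min|\tau_0'|$. If $\sigma$ is small, then $\tau_0\in\E_\sigma$ and $|\Im\tau_0(x)|>\gamma\sigma$ whenever $|\Im x|=\sigma$. Every $\tau$ in a neighbourhood of $\tau_0$ in $\E_\sigma$ satisfies the same inequality, as well as $\Lambda(\tau)<2\Lambda(\tau_0)$. By (1), the lower bound holds almost everywhere in this neighbourhood with $C=9\Lambda(\tau_0)$.

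For the upper bound, let $\mathcal H$ be the Hilbert space with orthonormal basis $(e^{-\sigma|m|}e_m)_{m\in\Z}$. For $f\in\mathcal H$, the $m$-th Fourier coefficient of $\lt_\tau f$ is
\[
\frac1{2\pi}\int_0^{2\pi}f(x)e^{-im\tau(x)}\,dx\,.
\]
Moving the contour to a line $\Im x=\pm\sigma$ on which $m\Im\tau\leq0$ bounds this by $e^{-\gamma\sigma|m|}\|f\|_{\mathcal H}$. Hence the singular values of $\lt_\tau$ on $\mathcal H$ satisfy $s_n=O(e^{-(\gamma-1)\sigma n/2})$. Weyl's inequality $|\lambda_n|^n\leq s_1\cdots s_n$ then gives $|\lambda_n|=O(e^{-(\gamma-1)\sigma n/4})$, and we may take $c=(\gamma-1)/5$.
\end{proof}

\end{document}
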